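# Uniqueness of a Lorentzian manifold with null-convex boundary from partial boundary data for a semilinear wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A time-dependent Lorentzian metric is recovered from boundary measurements for a semilinear wave equation. The sources lie on one arbitrarily small part of the boundary and the receivers on another, possibly disjoint, part. If the boundary is timelike and null-convex, these data determine the manifold, the metric, the potential and the non-linearity, up to the natural gauge, in the whole region that signals from the sources to the receivers can visit. The proof represents points by their arrival time functions, which are shown to be smooth on a dense open set of receivers. The same idea removes the assumption on conjugate points from the theorem of Hintz and Uhlmann on boundary light observation sets.

## 1. Introduction

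This paper concerns an inverse boundary value problem for a non-linear wave equation on a spacetime with timelike boundary. Waves are generated on a small open part of the boundary and recorded on another one. The rest of the boundary is unknown and reflects the waves. We show that these measurements determine the spacetime wherever finite speed of propagation allows it, provided that the boundary is convex along light rays. With measurements on the whole boundary such a result is due to Hintz, Uhlmann and Zhai [HUZ2]. To our knowledge the partial data problem has been open, even when the sources and the receivers occupy the same set.

In physical terms, one may think of two ultrasound probes placed on a body whose shape and anisotropic wave speed are unknown and change in time. Waves sent from the first probe interact where they cross, and the crossing point acts as a new source. The difficulty is that reflections and caustics create further crossings, whose signals could hide or cancel the one we want.

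We overcome this with the main idea of Pavlechko and Saksala [PS], who recovered a Riemannian manifold with strictly convex boundary from travel times to a small part of the boundary. They observed that, for a given source, every open part of the boundary contains a receiver which is reached by a single fastest ray without conjugate points. There the travel time can be differentiated. In our problem such a receiver has a second use: the signal from the first crossing reaches it strictly before the signal from any later one.

### 1.1. Main theorem and the standing assumptions

Fix integers $n\ge2$ and $m\ge3$ and a time $T>0$. Let $N$ be a smooth, compact, connected $n$-manifold with non-empty boundary, and let
$$M=\mathbb R\times N,\qquad g=-\beta\,dt^2+\kappa_t ,$$
where $\beta$ is a smooth positive function on $M$ and $\kappa_t$ is a smooth family of Riemannian metrics on $N$. Every globally hyperbolic spacetime with timelike boundary and compact Cauchy surfaces has this form [AFS]. We write $M^\circ$ for the interior and $\nu$ for the outward unit normal. We assume that $\partial M$ is *null-convex*, that is,
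$$g(\nabla_V\nu,V)\ge0\quad\text{for every null vector }V\in T\partial M .$$
It is *strictly null-convex* if the inequality is strict for $V\ne0$.

Let $q$ and $a$ be smooth real functions on $M$, with $a$ nowhere zero. We call $(M,g,q,a)$ *admissible*. With $\Box_g=\operatorname{div}_g\operatorname{grad}_g$, consider
$$
\begin{cases}
\Box_gu+qu+au^m=0&\text{in }(-\infty,T)\times N,\\
u=f&\text{on }(-\infty,T)\times\partial N,\\
u=0&\text{for }t\le0 .
\end{cases}\tag{1}
$$
Let $\Gamma^-,\Gamma^+\subset\partial N$ be non-empty open sets and put $U^\pm=(0,T)\times\Gamma^\pm$. The *partial Dirichlet-to-Neumann map* is
$$\Lambda f=\partial_\nu u|_{U^+},\qquad f\in C_c^\infty(U^-;\mathbb R)\text{ small}.$$

**Definition 1.** The partial boundary data of two admissible systems $(M_j,g_j,q_j,a_j)$, $j=1,2$, *coincide* if there are diffeomorphisms $\Gamma_1^\pm\to\Gamma_2^\pm$ with the following properties. After we use them to identify $U_1^\pm$ with $U_2^\pm$, the two metrics induced on $U^\pm$ agree, and $\Lambda_1(\varepsilon f)=\Lambda_2(\varepsilon f)$ for every $f\in C_c^\infty(U^-;\mathbb R)$ and all sufficiently small $\varepsilon$.

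For $v\in T_zN$ put $|v|_t^2=\kappa_t(v,v)/\beta(t,z)$. A *causal curve* is a Lipschitz curve $t\mapsto(t,\alpha(t))$ in $M$ with $|\dot\alpha|_t\le1$ almost everywhere. We write $x\le y$ if $x=y$ or a causal curve runs from $x$ to $y$. The corresponding future and past of a set $A$ are $J^+(A)$ and $J^-(A)$. The region to be recovered is
$$D=J^+(U^-)\cap J^-(U^+).$$
It is an open subset of $M$, and hence a manifold with boundary. Our main result is as follows.

**Theorem 2.** *Suppose that the partial boundary data of two admissible systems coincide. Then there are a diffeomorphism $\Psi\colon D_1\to D_2$ and a smooth function $c>0$ on $D_1$ such that*
$$
\Psi^*g_2=c^{\frac4{n-1}}g_1,\qquad
q_1=c^{\frac4{n-1}}\Psi^*q_2-\frac{\Box_{g_1}c}{c},\qquad
a_1=c^{\frac{n+3}{n-1}-m}\,\Psi^*a_2 .\tag{2}
$$
*The map $\Psi$ preserves the time orientation. On $U^\pm\cap D_1$ we have $\Psi=\mathrm{id}$ and $c=1$.*

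**Remark 3.** Nothing is assumed about conjugate points, trapped rays, the topology of $N_j$, or the size and position of $\Gamma^\pm$. If $q_1=q_2=0$, then (2) gives $\Box_{g_1}c=0$, which is the ambiguity found in [HUZ2].

Our second result concerns passive measurements. For $x\in M^\circ$ let $L(x)$ be the union of the future null geodesics from $x$, reflected at $\partial M$.

**Theorem 4.** *Let $(M_j,g_j)$, $j=1,2$, be as above, with strictly null-convex boundaries. Let $U_j\subset\partial M_j$ be open, and let $S_j$ be open with compact closure in $M_j^\circ$. Assume that the sets $L_j(x)\cap U_j$ are non-empty for $x\in S_j$ and distinct for distinct $x\in\overline{S_j}$. If a diffeomorphism $U_1\to U_2$ carries the family $\{L_1(x)\cap U_1:x\in S_1\}$ onto $\{L_2(x)\cap U_2:x\in S_2\}$, then the induced bijection $S_1\to S_2$ is a conformal diffeomorphism.*

Hintz and Uhlmann [HU] obtained this conclusion when no point of $S_j$ is conjugate to a point of $U_j$.

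### 1.2. Outline of the proof of Theorem 2

Section 3 is geometric. Its main result, Theorem 6, is the Lorentzian counterpart of the regularity theorem [PS, Theorem 4]. We also show there that arrival times separate points, and that two exceptional families of reflected rays are small.

In Section 4 we send Gaussian beams from $U^-$ along two rays and let them interact with a third beam. We prove that the earliest time at which an interaction can be detected on $\Gamma^+$ is the arrival time from the first meeting point of the two rays.

In Section 5 we compare two systems. Theorem 6, with time reversed, shows that every interior point of $D$ is a first meeting point. Matching the arrival time functions defines $\Psi$, and differentiating them shows that $\Psi$ is conformal. We then extend $\Psi$ to the boundary and read $a$ and $q$ from the amplitudes. Section 6 contains the proof of Theorem 4.

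### 1.3. The restrictions in Theorem 2 are necessary

By finite speed of propagation, the values of $q$ and $a$ outside $D$ have no influence on $\Lambda$. The function $c$ comes from the identity
$$
\Box_{\tilde g}u=c^{-\frac{n+3}{n-1}}\Big(\Box_g-\frac{\Box_gc}{c}\Big)(cu),\qquad \tilde g=c^{\frac4{n-1}}g .\tag{3}
$$
Suppose that two systems on $M$ are related by (2) with $\Psi=\mathrm{id}$, and that $c=1$ near $\partial M$. Then $u\mapsto cu$ maps solutions of the second system to solutions of the first, and the data coincide.

## 2. Some inverse problems for waves in spacetimes

### 2.1. Related problems with passive measurements

The representation of a Riemannian manifold by its boundary distance functions goes back to Kurylev; see [KKL]. It uses the closest boundary points, and so it needs the whole boundary. In [PS] these points are replaced by a dense set of boundary points outside the cut locus, found by an estimate of Hausdorff dimension.

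Kurylev, Lassas and Uhlmann [KLU] introduced light observation sets. They showed that the earliest observations in an open subset of a globally hyperbolic spacetime without boundary determine the conformal type of the set of sources. Observations on a reflecting boundary were studied in [HU]. The use of arrival times as coordinates in Lemma 16 comes from these works.

### 2.2. Related problems with active measurements

For linear waves and time-independent coefficients, boundary data determine the metric by the boundary control method [BK, KKL]. Disjoint sources and receivers were treated in [LO] under a spectral condition. On closed manifolds, Ylinen [Y] has recently shown that disjoint data for the linear equation do not determine the metric in general.

The use of non-linear interactions as interior sources is due to [KLU], and the conformal factor was studied in [LUW]. Interactions of three waves were used in [CLOP]. Feizmohammadi, Lassas and Oksanen [FLO] combined them with Gaussian beams and allowed disjoint sources and receivers. The idea of detecting the first intersection of rays by the earliest signal appears in [KLU, FLO]. Our recovery of the potential follows Feizmohammadi and Oksanen [FO]. In all these works the spacetime has no boundary, and the measurements are made in open subsets of it.

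With a timelike boundary and a known metric, the non-linearity was recovered in [HUZ1, LLPT]. The result closest to ours is [HUZ2], which determines $g$ and $a$ for a null-convex boundary when $n=3$, $m=4$, $q=0$ and $\Gamma^\pm=\partial N$. See also [UZ]. In [HUZ2] reflections are removed by a scattering control argument, which uses sources at the points of reflection. With partial data these points are not accessible.

## 3. Arrival time functions on spacetimes with null-convex boundary

Until the end of Section 5 only times near $[0,T]$ matter. We therefore modify $g$ outside $-1\le t\le T+1$ so that it is independent of $t$ for large $|t|$, and we use null-convexity only for $-1<t<T+1$. We also embed $N$ in a closed manifold and extend $g$, so that geodesics can be continued past $\partial M$.

A *covector of a null geodesic* $\gamma$ is $g(\dot\gamma,\cdot)$, for an affine parameter of either orientation. The null lines at a point form an $(n-1)$-sphere, and we call them *null directions*. The *arrival time functions* of $x\in M$ are
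$$r_x^+(z)=\min\{s:x\le(s,z)\},\qquad r_x^-(z)=\max\{s:(s,z)\le x\},\qquad z\in N.$$
The extrema are attained by the Arzelà–Ascoli theorem.

**Definition 5.** Let $x\in M^\circ$ and $0<t(x)<T$. A point $z\in\partial N$ is *future regular* for $x$ if there are neighborhoods $B\subset M^\circ$ of $x$ and $W\subset\partial N$ of $z$ such that:

1. The function $(x',z')\mapsto r^+_{x'}(z')$ is smooth and less than $T$ on $B\times W$.
2. For $(x',z')\in B\times W$, exactly one causal curve joins $x'$ to $(r^+_{x'}(z'),z')$. It is a null geodesic that meets $\partial M$ only at its endpoint, and transversally there.
3. The direction of this geodesic at $x'$ is smooth in $(x',z')$. For fixed $x'$ it gives a diffeomorphism of $W$ onto an open set of null directions.

The main result of this section is the following.

**Theorem 6.** *Let $x\in M^\circ$ and $0<t(x)<T$. The future regular points of $x$ form an open and dense subset of $\{z\in\partial N:r_x^+(z)<T\}$. For such a point $z$, the covector of the geodesic at $x$ is a multiple of $d_xr_x^+(z)\neq0$. At the endpoint it restricts on $T\partial M$ to a multiple of $dt-d_zr_x^+(z)$, which is timelike for the induced metric.*

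Replacing $t$ by $T-t$ gives the notion of a *past regular* point and the same theorem for $r_x^-$ on $\{r_x^->0\}$.

### 3.1. Fastest curves

The first lemma is the null version of Bishop's theorem [B], and it is also found in [HU].

**Lemma 7.** *A null geodesic in $M$ that is tangent to $\partial M$ at one of its points is contained in $\partial M$.*

*Proof.* In boundary normal coordinates $(\rho,y)$ we have $g=d\rho^2+h_\rho$, with $\rho\ge0$ in $M$. Along the geodesic,
$$\ddot\rho=\tfrac12\partial_\rho h_\rho(\dot y,\dot y),\qquad h_\rho(\dot y,\dot y)=-\dot\rho^2 .$$
Near a tangency, $\dot y$ is thus within $O(\rho+\dot\rho^2)$ of an $h_0$-null vector. Null-convexity says that $\partial_\rho h_\rho|_{\rho=0}\le0$ on such vectors. Hence $\ddot\rho\le C(\rho+\dot\rho^2)$.

The function $w=1-e^{-C\rho}\ge0$ satisfies $\ddot w\le Cw$, and $w=\dot w=0$ at the tangency. Integrating twice shows that $w=0$ nearby. So the set of tangencies is both open and closed. ∎

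The earliest time at which a causal curve can complete a given Lipschitz path $\alpha(\sigma)$ in $N$ is found by solving $dt/d\sigma=|\alpha'(\sigma)|_t$. By uniqueness and Gronwall's inequality, this time is a strictly increasing Lipschitz function of the starting time. The Lipschitz constant is controlled by the length of $\alpha$. Adding short segments at the ends of a path, we see that $r_x^\pm(z)$ is Lipschitz in $(x,z)$. In particular the relation $\le$ is closed and $D$ is open.

We call a causal curve from $x$ to $(s,z)$ *fastest* if $s=r_x^+(z)$. By the strict monotonicity above, every subarc of a fastest curve is fastest. Hence no two of its points are joined by a timelike curve. It follows from local causality theory [M] that its arcs in $M^\circ$ are unbroken null geodesics.

**Lemma 8.** *Let $x\in[0,T]\times N$ and $z\in\partial N$ satisfy $r_x^+(z)<T$, and put $y=(r_x^+(z),z)$.*

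*(a) If $x\in M^\circ$, then every causal curve from $x$ to $y$ is a null geodesic that meets $\partial M$ only at $y$, and transversally there.*

*(b) If $x\ne y$, then some null geodesic in $M$ joins $x$ to $y$.*

*Proof.* (a) Such a curve $(t,\alpha(t))$ is fastest. It is therefore a null geodesic until the first time $t_0$ at which it meets $\partial M$, and it is transversal there by Lemma 7. Suppose that it continues beyond $t_0$.

Choose coordinates centered at $\alpha(t_0)$ in which $N$ is a half-space, and let $|\cdot|$ be the norm $|\cdot|_{t_0}$ at the origin. Then
$$\alpha(t_0-\varepsilon)=-\varepsilon v+O(\varepsilon^2),\qquad\alpha(t_0+\varepsilon)=\varepsilon w_\varepsilon .$$
Here $|v|=1$, and $v$ has some distance $\delta>0$ from the half-space. The vector $w_\varepsilon$ lies in the half-space and $|w_\varepsilon|\le1+O(\varepsilon)$. The parallelogram law gives $|v+w_\varepsilon|^2\le4-\delta^2+O(\varepsilon)$. For small $\varepsilon$, the straight segment between the two points can thus be completed in time less than $2\varepsilon$. This contradicts the fact that subarcs are fastest.

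(b) Approximate $x$ by interior points, and take a limit of the geodesics given by (a). ∎

### 3.2. Regularity and separation of points

For a smooth family of null geodesics with variation field $J$, the quantity $g(J,\dot\gamma)$ is constant along $\gamma$. So if the geodesics run from $x$ to $y$ and have covectors $\xi$ and $\zeta$ there, the variations of the endpoints satisfy
$$\langle\xi,\delta x\rangle=\langle\zeta,\delta y\rangle .\tag{4}$$

*Proof of Theorem 6.* Openness is clear from the definition. Consider the pairs $(x',\theta)$ of an interior point and a null direction whose geodesic hits $\partial M$ before time $T$. By Lemma 7 they form an open set, on which the first hitting point $(\tau(x',\theta),e(x',\theta))\in\mathbb R\times\partial N$ is smooth.

The map $e(x,\cdot)$ acts between manifolds of dimension $n-1$. By the theorems of Sard and Rademacher, almost every $z$ is both a regular value of this map and a point of differentiability of $r_x^+|_{\partial N}$. We show that every such $z$ with $r_x^+(z)<T$ is future regular.

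Let $\theta$ be the initial direction of a fastest curve from $x$ to $y=(r_x^+(z),z)$. By Lemma 8, $e(x,\theta)=z$. Near $(x,z)$ the implicit function theorem gives a smooth solution $\theta(x',z')$ of $e(x',\cdot)=z'$, unique near $\theta$. Put $b(x',z')=\tau(x',\theta(x',z'))$. Then $b(x',z')\ge r^+_{x'}(z')$, with equality at $(x,z)$. Hence $d_zb=d_zr_x^+$ there. By (4),
$$\xi=\langle\zeta,\partial_t\rangle\,d_xb,\qquad \zeta|_{T\partial M}=\langle\zeta,\partial_t\rangle\,(dt-d_zb).\tag{5}$$
An outgoing null direction at $y$ is determined by its tangential part. Thus $d_zr_x^+(z)$ determines the fastest curve, which is therefore unique.

If $(x',z')\to(x,z)$, then by compactness and this uniqueness the initial directions of all the corresponding fastest curves tend to $\theta$. So they equal $\theta(x',z')$ near $(x,z)$, and $r^+=b$ there. This proves the three properties in Definition 5. The statements on covectors follow from (4), as in (5). The restriction of a null covector that is transversal to $\partial M$ is timelike. ∎

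In the next lemma the two points may lie on the boundary.

**Lemma 9.** *Let $x,\tilde x\in[0,T]\times N$. Suppose that $r_x^+=r_{\tilde x}^+=b$ on a non-empty open set $W\subset\partial N$, where $b<T$ is smooth and has a spacelike graph. Then $x=\tilde x$.*

*Proof.* Shrink $W$ so that the graph contains neither point. For $z\in W$, Lemma 8 gives a null geodesic $\gamma_z$ in $M$ from $x$ to $y=(b(z),z)$. If it were contained in $\partial M$, its points just before $y$ would lie strictly below the spacelike graph, contrary to the definition of $r_x^+$. By Lemma 7, $\gamma_z$ is therefore transversal at $y$ and lies in $M^\circ$ between its endpoints.

Let $p$ be a point of $\gamma_z$ just before $y$. Near $y$, the future light cone of $p$ meets $\partial M$ in the graph of a smooth function $b_p$. We have $b_p\ge b$, with equality at $z$. By (4), the covector of $\gamma_z$ at $y$ restricts to a multiple of $dt-db_p(z)=dt-db(z)$. The same argument applies to $\tilde x$, so both points lie on the same null geodesic ending at $y$.

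Suppose that they differ, say $t(x)<t(\tilde x)$. Then $\tilde x$ lies strictly between the endpoints of $\gamma_z$ for every $z\in W$. If $z'\ne z$, the geodesics $\gamma_z$ and $\gamma_{z'}$ have different directions at $\tilde x$, since they exit at different points. Following $\gamma_{z'}$ up to $\tilde x$ and then $\gamma_z$ gives a fastest curve with a corner in $M^\circ$. This is impossible. ∎

### 3.3. The size of the exceptional sets of rays

Let $H\subset T^*\partial M$ be the set of timelike covectors. Each $\eta\in H$ is the restriction of exactly one null covector whose geodesic enters $M^\circ$ as $t$ increases. If this geodesic returns to $\partial M$ before time $T+1$, let $\mathcal B\eta\in H$ be the restriction of its covector at the point of return. By Lemma 7, $\mathcal B$ is a diffeomorphism between open subsets of $H$. It commutes with multiplication by non-zero real numbers. By (4) it preserves the canonical one-form, and hence the symplectic volume.

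For $\eta$ with $0<t(\eta)<T$, the *ray* $\gamma_\eta$ is the union of the segments generated by $\eta,\mathcal B\eta,\mathcal B^2\eta,\dots$, stopped at time $T$. We call $\eta$ and its ray *tame* if time $T$ is reached after finitely many segments. We put
$$H^1=\{\eta\in H:\langle\eta,\partial_t\rangle=1\},$$
which is a manifold of dimension $2n-1$.

**Lemma 10.** *Over $(0,T)\times\partial N$ the following hold.*

*(a) Almost every $\eta\in H^1$ is tame.*

*(b) The pairs $(\eta_1,\eta_2)\in H^1\times H^1$ whose rays have a common point on $\partial M$ form a set of Hausdorff dimension at most $3n-2$.*

*Proof.* (a) We adapt the classical recurrence argument for billiards; compare [Ha]. Let $\xi$ be the covector along a ray, and let $E=\langle\xi,\partial_t\rangle$. This quantity is unchanged at reflections, and Hamilton's equations give $|dE/dt|\le C|E|$ between them. So the orbit of a non-tame $\eta$ with $1\le E\le2$ stays in the set $H\cap\{0<t<T,\ |E|\le C'\}$, which has finite volume.

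For rational $s$, let $A_s$ be the set of these non-tame $\eta$ for which $t(\eta)<s<t(\mathcal B\eta)$. Since $t$ increases along orbits and $\mathcal B$ is injective, the sets $\mathcal B^kA_s$, $k\ge0$, are disjoint. They have equal volume, so this volume is zero. Taking the union over $s$ and using homogeneity proves (a).

(b) Up to normalization, such a pair is $(\mathcal B^{-k}\eta,\mathcal B^{-l}\eta')$, where $k,l\ge0$ and $\eta,\eta'\in H^1$ have the same base point. The pairs $(\eta,\eta')$ form a manifold of dimension $n+2(n-1)$. Our set is thus covered by countably many smooth images of manifolds of dimension $3n-2$. ∎

We will also use the following observation, in which $y_1$ is the base point of $\eta_1$.

> $(*)$ If $\gamma_{\eta_1}$ and $\gamma_{\eta_2}$ pass through $x\in M^\circ$ in different directions, and only one causal curve joins $y_1$ to $x$, then $x$ is the first meeting point of the two rays.

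Indeed, switching from the first ray to the second at an earlier meeting point would give another such curve.

## 4. Reconstruction of the arrival time functions

In this section we work with a single admissible system. We write $P=\Box_g+q$ and define the truncated arrival time functions
$$R_x^+=\min(r_x^+,T)\big|_{\Gamma^+},\qquad R_x^-=\max(r_x^-,0)\big|_{\Gamma^-}.$$
A point $x$ lies in $D$ exactly when $R_x^+\not\equiv T$ and $R_x^-\not\equiv0$.

### 4.1. Linearization

We use the standard theory of the linear mixed problem [Hö, Section 24.1]. Suppose that $F\in H^k$ and $f\in H^{k+1}$, $k\ge0$, vanish for $t\le0$. Then the problem $Pv=F$, $v|_{\partial M}=f$, has a unique solution $v\in H^{k+1}((-\infty,T)\times N)$ that vanishes for $t\le0$. It depends continuously on $(F,f)$. By finite speed of propagation, it is supported in the causal future of their supports.

For $f_1,f_2,f_3\in C_c^\infty(U^-;\mathbb C)$, let $v_1,v_2,v_3$ be the solutions with $F=0$. For $f_0\in C_c^\infty(U^+;\mathbb C)$, let $v_0$ be the solution of the backward problem, which vanishes for $t\ge T$. The index $0$ will always refer to backward waves and rays.

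**Lemma 11.** *The data determine*
$$I(f_0,f_1,f_2,f_3)=\int_{D}a\,v_0v_1v_2v_3^{m-2}\,dV_g .$$

*Proof.* Let $v$ be the linear solution with real boundary value $f$. Let $G$ be the solution operator of $P$ with zero boundary values. Problem (1) with boundary value $\varepsilon f$ reads $u=\varepsilon v-G(au^m)$. For large $k$, the $H^k$ functions that vanish for $t\le0$ form a Banach algebra. So the implicit function theorem gives a unique small solution, and
$$u=\varepsilon v+\varepsilon^mw+O(\varepsilon^{m+1}),\qquad w=-G(av^m).$$
Thus $\Lambda$ determines $\partial_\nu w|_{U^+}$. Green's formula gives
$$\int_{U^+}f_0\,\partial_\nu w\,dS_g=-\int a\,v_0v^m\,dV_g ,$$
and the last integrand is supported in $D$. The claim follows by polarization in $f$ and complex multilinear extension. ∎

### 4.2. Gaussian beams

For every $\eta\in H$ with base point $y\in U^\pm$ we fix boundary values
$$f_{\eta,\lambda}=\chi e^{i\lambda\psi},\qquad\lambda\ge1.$$
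Here $\chi\in C_c^\infty(U^\pm)$ equals $1$ near $y$. The smooth phase satisfies $\psi(y)=0$, $d\psi(y)=\eta$, and $\operatorname{Im}\psi\ge\delta\operatorname{dist}(\cdot,y)^2$ on $\operatorname{supp}\chi$ for some $\delta>0$. Distances refer to an auxiliary Riemannian metric.

A family of numbers is *negligible* if it is $O(\lambda^{-k})$ for every $k$. A family of functions is *negligible on a set* if this holds uniformly near each point of the set.

The next lemma is the classical construction of reflected Gaussian beams [R]; see also [KKL, HUZ1]. We recall it in the form that we need.

**Lemma 12.** *Let $\eta\in H$ be based at $y\in U^-$, let $v$ be the forward solution with boundary value $f_{\eta,\lambda}$, and let $p\in\gamma_\eta$. On $[0,T]\times N$ the following hold.*

*(a) The function $v$ is bounded by a constant times a power of $\lambda$.*

*(b) It is negligible outside $\gamma_\eta\cup J^+(p)$.*

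*(c) If $p\in M^\circ$, then near $p$, up to a negligible term,*
$$v=e^{i\lambda\varphi}\big(A_0+\lambda^{-1}A_1+O(\lambda^{-2})\big).$$
*Here $\varphi(p)=0$, $d\varphi(p)$ is the covector of the ray, $\operatorname{Im}\varphi\ge\delta\operatorname{dist}(\cdot,\gamma_\eta)^2$ for some $\delta>0$, and $A_0(p)\ne0$.*

*The same statements hold, with time reversed, for backward solutions from $U^+$.*

*Proof.* Part (a) follows from the linear theory and Sobolev embedding. For the other parts one solves
$$
g(d\varphi,d\varphi)=0,\qquad 2g(d\varphi,dA_k)+(\Box_g\varphi)A_k=iPA_{k-1},\qquad A_{-1}=0,\tag{6}
$$
to infinite order along the first segment of the ray. The conditions on $\partial M$ near $y$ are $\varphi=\psi$, $A_0=\chi$, and $A_k=0$ for $k\ge1$. We take $d\varphi(y)$ to be the covector of the ray.

By transversality, these conditions and (6) determine the Taylor series at $y$. Along the segment, the Hessian of $\varphi$ then solves a Riccati equation. The higher derivatives of $\varphi$ and the derivatives of the $A_k$ solve linear equations. At $y$, the imaginary part of the Hessian has the tangent of the ray in its kernel and is positive definite on $T_y\partial M$. By [R], the Riccati equation therefore has a solution on the whole segment, whose imaginary part stays positive definite transversally to the ray. Also $A_0\ne0$ on the ray.

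Borel summation and a cutoff near the segment give an approximate solution $e^{i\lambda\varphi}A$ with $A\sim\sum\lambda^{-k}A_k$. At the next reflection point, transversality shows that its trace has a phase of the same type as $\psi$. We start a new beam there with the opposite boundary values, and we continue until we have passed $p$.

Finally, multiply the sum of the beams by a function of $t$ that drops from $1$ to $0$ over a short interior arc of the ray strictly after $p$. The errors in the equation and in the boundary values are negligible, with all derivatives, outside this arc. By the linear theory and the closedness of $\le$, the difference from $v$ is negligible outside the causal future of the arc. This future is contained in $J^+(p)\setminus\{p\}$, which proves (b) and (c). ∎

### 4.3. Detection of the first meeting point

We write $I_\lambda(\eta_0,\eta_1,\eta_2,\eta_3)$ for the value of $I$ on the functions $f_{\eta_j,\lambda}$, and $\gamma_j$ for the corresponding rays.

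**Lemma 13.** *Let $\eta_0$ be based at $y_0\in U^+$, and let $\eta_1,\eta_2,\eta_3$ be based in $U^-$. Suppose that the four rays pass through $x\in M^\circ$ with pairwise non-parallel covectors satisfying*
$$\xi_0+\xi_1+\xi_2+(m-2)\xi_3=0.\tag{7}$$
*Suppose also that $x$ is the first meeting point of $\gamma_1$ and $\gamma_2$, and that only one causal curve joins $x$ to $y_0$. Then the integrand of $I_\lambda$ is negligible away from $x$, and $\lambda^{(n+1)/2}I_\lambda$ has a non-zero limit.*

*Proof.* We apply Lemma 12(b) three times. With $p=x$ it shows that $v_1v_2$ is negligible outside $J^+(x)$. With $p=y_0$ it shows that $v_0$ is negligible outside $J^-(y_0)$. The set $J^+(x)\cap J^-(y_0)$ is the arc of $\gamma_0$ from $x$ to $y_0$. No point $p$ of $\gamma_1$ after $x$ satisfies $p\le y_0$, since this would give a second causal curve from $x$ to $y_0$. Using such a point $p$, we see that $v_1$ is negligible on the arc, except at $x$.

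Near $x$ the product of the beams has the phase $S=\varphi_0+\varphi_1+\varphi_2+(m-2)\varphi_3$. We have $S(x)=0$, and $dS(x)=0$ by (7). Since the rays have different directions, $\operatorname{Im}S\ge\delta\operatorname{dist}(\cdot,x)^2$. Rescaling the coordinates by $\lambda^{-1/2}$ and using dominated convergence gives
$$
\lim_{\lambda\to\infty}\lambda^{\frac{n+1}2}\int e^{i\lambda S}\big(b+O(\lambda^{-1})\big)\,dV_g=K\,b(x)\tag{8}
$$
for smooth $b$, where the integral is over a small neighborhood of $x$. The constant $K$ is a convergent complex Gaussian integral, so $K\ne0$. In our case $b(x)$ is $a(x)$ times a product of non-zero leading amplitudes. ∎

For $\eta_1,\eta_2\in H$ based in $U^-$, let $E(\eta_1,\eta_2)$ be the set of points $y_0\in U^+$ with the following property. There are $\eta_0\in H$ based at $y_0$, $\eta_3\in H$ based in $U^-$, and real numbers $s_1,s_2\ne0$, such that $I_\lambda(\eta_0,s_1\eta_1,s_2\eta_2,\eta_3)$ is not negligible. The earliest detection time is
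$$\Theta_{\eta_1,\eta_2}(z)=\inf\big(\{s:(s,z)\in E(\eta_1,\eta_2)\}\cup\{T\}\big),\qquad z\in\Gamma^+ .$$
By Lemma 11 this function is determined by the data.

**Proposition 14.** *(a) If $\gamma_1$ and $\gamma_2$ are tame and disjoint, then $\Theta_{\eta_1,\eta_2}\equiv T$.*

*(b) If they meet, and their first meeting point $x$ is in $M^\circ$, then $\Theta_{\eta_1,\eta_2}=R_x^+$ on an open and dense subset of $\Gamma^+$.*

*Proof.* (a) Apply Lemma 12(b) to each ray, with $p$ its point at time $T$. Then $v_1v_2$ is negligible everywhere, while $v_0$ and $v_3$ are polynomially bounded. Hence $E(\eta_1,\eta_2)$ is empty.

(b) The product $v_1v_2$ is negligible outside $J^+(x)$, and $v_0$ is negligible outside $J^-(y_0)$. So $E(\eta_1,\eta_2)\subset J^+(x)$, which gives $\Theta_{\eta_1,\eta_2}\ge R_x^+$. In particular equality holds where $R_x^+=T$.

The two rays have different directions at $x$, as otherwise they would have met earlier. Let $z\in\Gamma^+$ be future regular for $x$, and let $\gamma_0$ be the geodesic from $x$ to $y_0=(r_x^+(z),z)\in U^+$. After discarding at most two points $z$, we may assume that $\gamma_0,\gamma_1,\gamma_2$ have distinct directions at $x$.

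A plane contains at most two null lines, so any three distinct null directions are linearly independent. Our three directions span a three-dimensional Lorentzian space, whose null directions form a circle. Choose a fourth direction on this circle, close to that of $\gamma_1$. The ray $\gamma_1$ has finitely many reflections before $x$, all of them transversal. So the backward reflected geodesic in the fourth direction follows $\gamma_1$ and reaches the open set $U^-$. This gives a ray $\gamma_3$ from $U^-$ through $x$.

The four covectors satisfy a linear relation in which no coefficient vanishes. After rescaling them we have (7). Lemma 13 now gives $y_0\in E(\eta_1,\eta_2)$, and so $\Theta_{\eta_1,\eta_2}(z)=R_x^+(z)$. By Theorem 6, the points $z$ that we used form an open and dense subset of the open set $\{R_x^+<T\}$. Adding the interior of $\{R_x^+=T\}$ gives an open and dense subset of $\Gamma^+$. ∎

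## 5. The proof of Theorem 2

Let two admissible systems have coinciding data. Over $U^\pm$ they have the same set $H$, and we use the same functions $f_{\eta,\lambda}$ for both. So they have the same functions $\Theta_{\eta_1,\eta_2}$. We write $D_j^\circ=D_j\cap M_j^\circ$, and we begin by matching the interior points.

**Lemma 15.** *There is a homeomorphism $\Psi\colon D_1^\circ\to D_2^\circ$ such that $R^\pm_{\Psi(x)}=R_x^\pm$ for all $x\in D_1^\circ$.*

*Proof.* Let $x_0\in D_1^\circ$, and let $z_0\in\Gamma^-$ be past regular for $x_0$. Such a point exists by Theorem 6. Take neighborhoods $B\subset D_1^\circ$ and $W\subset\Gamma^-$ as in Definition 5. For $(x,z)\in B\times W$ put
$$\eta(x,z)=dt-d_zr_x^-(z)\in H^1,\quad\text{based at }(r_x^-(z),z).$$
In $M_1$ the ray of $\eta(x,z)$ reaches $x$ without reflections. Hence the map $(x,z)\mapsto(\eta(x,z),t(x))$ has a smooth left inverse. Both of its spaces have dimension $2n$, so it is a local diffeomorphism. In particular $\eta$ is a submersion.

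For $z_1\ne z_2$ in $W$ consider the map
$$(x,z_1,z_2)\mapsto(\eta_1,\eta_2)=\big(\eta(x,z_1),\eta(x,z_2)\big).$$
It is an immersion of a manifold of dimension $3n-1$. Indeed, a vector in the kernel of its differential has $\delta z_1=\delta z_2=0$, and $\delta x$ is tangent to two rays with different directions. We now apply Lemma 10 in $M_2$. For almost every $(x,z_1,z_2)$, the rays of $\eta_1$ and $\eta_2$ in $M_2$ are tame and have no common boundary point.

Fix such a triple. By $(*)$, the rays in $M_1$ first meet at $x$. Proposition 14(b) gives $\Theta_{\eta_1,\eta_2}=R_x^+$ on an open dense set, and so $\Theta_{\eta_1,\eta_2}\not\equiv T$. By Proposition 14(a), the rays in $M_2$ must also meet. Their first meeting point $x'$ is interior, so part (b) applies to it as well. Arrival times are continuous, and $x'$ lies on the ray of $\eta_1$. Therefore
$$R^+_{x'}=R^+_x,\qquad r^-_{x'}(z_1)\ge r^-_x(z_1).$$
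Let $(x,z_1)\to(x_0,z_0)$ along such triples. By compactness we obtain $x_0'\in[0,T]\times N_2$ with
$$R^+_{x_0'}=R^+_{x_0},\qquad r^-_{x_0'}(z_0)\ge r^-_{x_0}(z_0)>0.\tag{9}$$
In particular $x_0'\in D_2$.

By Theorem 6, the function $R^+_{x_0}$ is smooth and less than $T$ on some open set, and its graph is spacelike for the common metric on $U^+$. So by Lemma 9 each of the sets $[0,T]\times N_j$ contains only one point with this function. Thus $\Psi(x_0)=x_0'$ is well defined and independent of $z_0$, and $\Psi$ is injective. Compactness and the same uniqueness show that $\Psi$ is continuous. By invariance of domain its image is open in the extension of $M_2$, and hence lies in $D_2^\circ$.

Exchanging the two systems gives a continuous inverse. By (9) and the density of the past regular points, $R^-_{\Psi(x)}\ge R^-_x$. The inverse map gives the opposite inequality. ∎

The next lemma turns arrival times into coordinates.

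**Lemma 16.** *Let $\Psi$ be a homeomorphism between neighborhoods of $x_1\in M_1^\circ$ and $x_2=\Psi(x_1)\in M_2^\circ$. Let $b_j(\cdot,z)$, $z\in W$, be smooth functions near $x_j$ such that $b_2(\Psi(\cdot),z)=b_1(\cdot,z)$. Suppose that for $j=1,2$ their differentials at $x_j$ are non-zero null covectors, whose directions fill a set with non-empty interior. Then $\Psi$ is a diffeomorphism near $x_1$, and $d\Psi(x_1)$ is conformal.*

*Proof.* An open set of null directions spans the cotangent space. So $n+1$ of the functions $b_2(\cdot,z)$ are coordinates near $x_2$, and $\Psi$ is smooth in these coordinates. The same holds for $\Psi^{-1}$.

The dual quadratic form of $\Psi^*g_2$ vanishes on an open subset of the null cone of $g_1$ in $T^*_{x_1}M_1$. The sphere of null directions is connected, so by analyticity the form vanishes on the whole cone. It is therefore a multiple of the dual form of $g_1$. The factor is positive because the signatures agree and $n\ge2$. ∎

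**Lemma 17.** *The map $\Psi$ of Lemma 15 extends to a conformal diffeomorphism $D_1\to D_2$. It preserves the time orientation and is the identity on $U^\pm\cap D_1$.*

*Proof.* Let $x\in D_1^\circ$. By Theorem 6 some $z\in\Gamma^+$ is future regular for both $x$ and $\Psi(x)$. Lemma 16, applied to $r^+$, shows that $\Psi$ is a conformal diffeomorphism of the interiors. It therefore maps null geodesics to null geodesics. It preserves the time orientation, since $d_xr^+$ is positive on future timelike vectors in both manifolds.

*Continuity at the boundary.* Let $p\in D_1\cap\partial M_1$. Every limit point of $\Psi(x)$ as $x\to p$ has the same functions $R^\pm$ as $p$, so it lies in $D_2$. It lies on $\partial M_2$, because $\Psi^{-1}$ is continuous on $D_2^\circ$.

Choose a smooth field of future null directions near $p$ that points strictly inward at $p$. Let $\sigma_x(s)$, $0\le s\le\varepsilon$, be the geodesic from $x$ in this direction, parametrized by elapsed time. For small $\varepsilon$ and $x\in D_1$ near $p$ we have $\sigma_x((0,\varepsilon])\subset D_1^\circ$. The image of this arc lies on a null geodesic $\sigma_x'$ of the extension of $M_2$. This geodesic depends smoothly on $x$, since it is determined by its position and direction at $\Psi(\sigma_x(\varepsilon))$.

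As $s\downarrow0$, the point $\Psi(\sigma_p(s))$ moves backward along $\sigma_p'$ and converges to a boundary point $p'$. This is the first backward exit point of $\sigma'_p$, and the exit is transversal by Lemma 7. So the exit point of $\sigma_x'$ tends to $p'$ as $x\to p$. For interior $x$ and any fixed $s>0$, the point $\Psi(x)$ lies on $\sigma'_x$ between this exit point and $\Psi(\sigma_x(s))$. Letting first $x\to p$ and then $s\to0$ gives $\Psi(x)\to p'$. Thus $\Psi$ extends continuously to $D_1$. The same is true of its inverse.

*Smoothness at the boundary.* Repeat the construction with a second field, different from the first at $p$. We obtain two smooth families of geodesics $(t,\alpha_x(t))$ and $(t,\tilde\alpha_x(t))$ through $\Psi(x)$. For $x=p$ their directions at $p'$ differ, because $\Psi$ is injective. The number $t(\Psi(x))$ solves $\alpha_x(t)-\tilde\alpha_x(t)=0$ in local coordinates, and some component of the left side has a non-zero $t$-derivative. By the implicit function theorem, $\Psi$ is smooth near $p$. The same holds for $\Psi^{-1}$, and conformality extends by continuity.

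*The measurement sets.* Let $y=(s,z)\in U^+\cap D_1$. Take interior points $x_k\to y$, and points $z_k\to z$ that are future regular for both $x_k$ and $\Psi(x_k)$. Then $y_k=(r^+_{x_k}(z_k),z_k)\to y$. The fastest curve from $x_k$ to $y_k$ lies in $D_1$. Its image is a null geodesic that meets $\partial M_2$ only at $\Psi(y_k)$. By Theorem 6 this image has the same initial direction as the fastest curve from $\Psi(x_k)$ to $y_k$. Hence $\Psi(y_k)=y_k$, and so $\Psi(y)=y$. The argument for $U^-$ is the same, with $R^-$ in place of $R^+$. ∎

It remains to compare the coefficients.

*Proof of Theorem 2.* Define $c$ by the first equation of (2). By Lemma 17 and Definition 1, $c=1$ on $U^\pm\cap D_1$. Let $\tilde q$ and $\tilde a$ be the right sides of the other two equations.

Let $v_j$ be the linear waves in $M_1$. Let $\tilde v_j$ be $c$ times the pullback by $\Psi$ of the corresponding waves in $M_2$. By (3) we have $(\Box_{g_1}+\tilde q)\tilde v_j=0$ on $D_1$, and Lemma 11 becomes
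$$
\int_{D_1}a_1v_0v_1v_2v_3^{m-2}\,dV_{g_1}=\int_{D_1}\tilde a\,\tilde v_0\tilde v_1\tilde v_2\tilde v_3^{m-2}\,dV_{g_1}.\tag{10}
$$

Fix $x\in D_1^\circ$. Let $z_0\in\Gamma^+$ be future regular and let $z_*\in\Gamma^-$ be past regular, in both cases for $x$ and for $\Psi(x)$. Let $\xi_0$ and $\zeta$ be covectors at $x$ of the two geodesics. We choose $z_*$ so that they are not parallel, and we scale $\zeta$ so that $g_1(\zeta,\xi_0)=-\frac12$. Since $n\ge2$, there is a unit covector $e$ orthogonal to both. Then $\omega(\sigma)=\zeta+\sigma e+\sigma^2\xi_0$ is null. For $\sigma\ne0$ the covectors
$$\xi_0,\qquad\xi_1=-\frac{\omega(\sigma)}{2\sigma^2},\qquad\xi_2=-\frac{\omega(-\sigma)}{2\sigma^2},\qquad\xi_3=\frac{\omega(0)}{(m-2)\sigma^2}$$
are pairwise non-parallel and satisfy (7).

For small $\sigma$, Definition 5 shows that the last three belong to the geodesics of points near $z_*$ that are past regular for both $x$ and $\Psi(x)$. Let $\eta_j$, $0\le j\le3$, be the restrictions of the covectors at the boundary endpoints $y_j$. The four segments lie in $D_1$. The map $\Psi$ carries them, with their covectors, to the segments generated by the same $\eta_j$ in $M_2$. By regularity and $(*)$, Lemma 13 applies in both manifolds. So for the boundary values $f_{\eta_j,\lambda}$, only a small neighborhood of $x$ contributes to (10).

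Near $x$, both $v_j$ and $\tilde v_j$ have the form in Lemma 12(c). Their phases and amplitudes solve (6) for the metric $g_1$, with the same boundary conditions and with the potentials $q_1$ and $\tilde q$ respectively. The potential does not enter the equations for $\varphi$ and $A_0$. These functions therefore have the same Taylor series along the segment for both waves, and we may identify them at the cost of a negligible error. Applying (8) to (10) gives $a_1(x)=\tilde a(x)$. Since $x$ was arbitrary, $a_1=\tilde a$ on $D_1$.

By the equation for $A_1$, the next amplitudes of the $j$th wave satisfy
$$\frac{\tilde A_1-A_1}{A_0}(x)=\frac i2Q_j,\qquad Q_j=\int_{y_j}^x(\tilde q-q_1)\,ds .$$
Here $s$ is the affine parameter on the segment whose covector at $x$ is $\xi_j$. Subtract the two sides of (10), multiply by $\lambda$, and apply (8) again. This gives
$$Q_0+Q_1+Q_2+(m-2)Q_3=0 .$$
For $j=1,2,3$ the covector $\xi_j$ has size comparable to $\sigma^{-2}$, so $Q_j=O(\sigma^2)$. The term $Q_0$ does not depend on $\sigma$. Hence $Q_0=0$.

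If $x$ moves slightly forward along its geodesic to $y_0$, then $z_0$ remains regular in both manifolds, and the fastest curve is the rest of the same geodesic. So the integral of $\tilde q-q_1$ over this remaining part also vanishes. Differentiating with respect to its starting point gives $\tilde q(x)=q_1(x)$. By continuity, (2) holds on all of $D_1$. ∎

## 6. The proof of Theorem 4

Here $g$ is not modified for large $|t|$. We use one result from [HU, Section 2]: if the boundary is strictly null-convex, a reflected null geodesic from an interior point has finitely many reflections in every bounded time interval.

Let $Z$ be the set of triples $(x,\theta,k)$ for which the future ray from $x\in M^\circ$ in the direction $\theta$ has a $k$th reflection point $\pi(x,\theta,k)$. By Lemma 7, $Z$ is a manifold and $\pi$ is smooth. The map $(x,\pi)\colon Z\to M^\circ\times\partial M$ is proper, because nearby rays follow a given ray through its finitely many reflections in any bounded time interval.

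For fixed $x$ we obtain a proper map $\pi_x\colon Z_x\to\partial M$ from an $(n-1)$-manifold, with image $L(x)\cap\partial M$. Call a point of the image *simple* if it has exactly one preimage and $d\pi_x$ is injective there. The following lemma takes the place of Theorem 6.

**Lemma 18.** *The simple points are open and dense in $L(x)\cap\partial M$.*

*Proof.* Openness follows from properness. Let $\eta\colon Z_x\to H^1$ give the normalized restriction of the covector at the reflection point. This map is an injective immersion, since we can follow the ray back to time $t(x)$. Formula (4) remains true across reflections, because the incoming and reflected covectors have the same restriction. So $\eta$ annihilates the image of $d\pi_x$.

Let $V\subset\partial M$ be an open set that meets $L(x)$, and let $\ell$ be the maximal rank of $d\pi_x$ on $\pi_x^{-1}(V)$. There is a point $y\in V\cap L(x)$ all of whose preimages have rank $\ell$. This is clear if $\ell=0$. Otherwise the image contains an $\ell$-dimensional submanifold, while the image of the points of smaller rank has Hausdorff dimension at most $\ell-1$ by Sard's theorem [S].

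Near each preimage of $y$, the map $\pi_x$ is a submersion onto an $\ell$-dimensional submanifold $Y$. Thus $\pi_x^{-1}(y)$ is a compact manifold of dimension $n-1-\ell$. Locally, $\eta$ immerses it into the affine space
$$\{\eta\in T_y^*\partial M:\ \eta|_{T_yY}=0,\ \langle\eta,\partial_t\rangle=1\}.$$
This space has the same dimension, so the local image is open in it. If $\ell<n-1$, a Euclidean norm of $\eta$ could then have no maximum on the compact fiber. Hence $\ell=n-1$ and the fiber is finite.

Near $y$, the set $L(x)\cap\partial M$ is therefore a finite union of smooth hypersurfaces with distinct conormals at $y$. Arbitrarily close to $y$ there are points that lie on only one of them, and these points are simple. ∎

*Proof of Theorem 4.* Identify $U_1$ with $U_2$, call this set $U$, and let $\Psi\colon S_1\to S_2$ be the induced bijection. If $x_k\to x$ in $M_j^\circ$, then smoothness and properness show that $L_j(x)\cap U$ is the set of cluster points in $U$ of sequences $y_k\in L_j(x_k)\cap U$. The sets $\overline{S_j}$ are compact, and the observations separate their points. It follows that $\Psi$ and $\Psi^{-1}$ are continuous.

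Let $x_1\in S_1$ and $x_2=\Psi(x_1)$. By Lemma 18, their common observation set contains a point $y$ that is simple for both. Choose coordinates $(s,z)$ on $U$ near $y$ in which this set is $\{s=0\}$. By properness and the implicit function theorem, for $x$ near $x_j$ the set $L_j(x)\cap U$ is, near $y$, the graph $s=b_j(x,z)$ of a smooth function. Moreover $z$ parametrizes an open set of null directions at $x_j$. By (4), $d_xb_j$ is a non-zero null covector in the corresponding direction.

We have $b_2(\Psi(x),z)=b_1(x,z)$ for $x$ near $x_1$. So Lemma 16 applies at every point of $S_1$, and $\Psi$ is a conformal diffeomorphism. ∎

## References

[AFS] L. Aké Hau, J. L. Flores, and M. Sánchez. Structure of globally hyperbolic spacetimes-with-timelike-boundary. *Rev. Mat. Iberoam.* 37, 2021.

[B] R. L. Bishop. Infinitesimal convexity implies local convexity. *Indiana Univ. Math. J.* 24, 1974.

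[BK] M. Belishev and Y. Kurylev. To the reconstruction of a Riemannian manifold via its spectral data (BC-method). *Comm. Partial Differential Equations* 17, 1992.

[CLOP] X. Chen, M. Lassas, L. Oksanen, and G. P. Paternain. Detection of Hermitian connections in wave equations with cubic non-linearity. *J. Eur. Math. Soc.* 24, 2022.

[FLO] A. Feizmohammadi, M. Lassas, and L. Oksanen. Inverse problems for nonlinear hyperbolic equations with disjoint sources and receivers. *Forum Math. Pi* 9, 2021.

[FO] A. Feizmohammadi and L. Oksanen. Recovery of zeroth order coefficients in non-linear wave equations. *J. Inst. Math. Jussieu* 21, 2022.

[Ha] B. Halpern. Strange billiard tables. *Trans. Amer. Math. Soc.* 232, 1977.

[Hö] L. Hörmander. *The Analysis of Linear Partial Differential Operators III*. Springer, 1985.

[HU] P. Hintz and G. Uhlmann. Reconstruction of Lorentzian manifolds from boundary light observation sets. *Int. Math. Res. Not.*, 2019.

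[HUZ1] P. Hintz, G. Uhlmann, and J. Zhai. An inverse boundary value problem for a semilinear wave equation on Lorentzian manifolds. *Int. Math. Res. Not.*, 2022.

[HUZ2] P. Hintz, G. Uhlmann, and J. Zhai. The Dirichlet-to-Neumann map for a semilinear wave equation on Lorentzian manifolds. *Comm. Partial Differential Equations* 47, 2022.

[KKL] A. Katchalov, Y. Kurylev, and M. Lassas. *Inverse Boundary Spectral Problems*. Chapman & Hall/CRC, 2001.

[KLU] Y. Kurylev, M. Lassas, and G. Uhlmann. Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations. *Invent. Math.* 212, 2018.

[LLPT] M. Lassas, T. Liimatainen, L. Potenciano-Machado, and T. Tyni. Stability and Lorentzian geometry for an inverse problem of a semilinear wave equation. *Anal. PDE* 18, 2025.

[LO] M. Lassas and L. Oksanen. Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets. *Duke Math. J.* 163, 2014.

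[LUW] M. Lassas, G. Uhlmann, and Y. Wang. Inverse problems for semilinear wave equations on Lorentzian manifolds. *Comm. Math. Phys.* 360, 2018.

[M] E. Minguzzi. Lorentzian causality theory. *Living Rev. Relativ.* 22, 2019.

[PS] E. Pavlechko and T. Saksala. Uniqueness of the partial travel time representation of a compact Riemannian manifold with strictly convex boundary. arXiv:2201.01887, 2022.

[R] J. Ralston. Gaussian beams and the propagation of singularities. In *Studies in Partial Differential Equations*, MAA Stud. Math. 23, 1982.

[S] A. Sard. Hausdorff measure of critical images on Banach manifolds. *Amer. J. Math.* 87, 1965.

[UZ] G. Uhlmann and Y. Zhang. Inverse boundary value problems for wave equations with quadratic nonlinearities. *J. Differential Equations* 309, 2022.

[Y] L. Ylinen. Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral threshold. arXiv:2610.00871, 2026.
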